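\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{proposition*}{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\mathfrak t}
\newcommand{\kg}{\mathfrak k}
\newcommand{\ag}{\mathfrak a}
\newcommand{\git}{/\!\!/}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{I\!H}
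\newcommand{\infdex}{\mathrm{infdex}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\anti}{\mathrm{anti}}

\title{The zeroes of the moment map and intersection cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the intersection cohomology of the reduced space of a cotangent bundle $T^*N$, for any action of a compact Lie group $G$ on a manifold $N$. It is the ordinary cohomology of $N/G$ with the singular orbits removed. The same argument gives the characteristic cycle of the intersection complex of any algebraic quotient with orthogonal slices. This cycle is irreducible for the moduli spaces of semistable vector bundles on a curve. As applications, the infinitesimal index computes the intersection pairing, and the Donaldson--Thomas invariants of a symmetric quiver are identified with Betti numbers of manifolds and with local Euler obstructions.
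\end{abstract}
\maketitle

\section*{Introduction}

Consider a compact Lie group $G$, with Lie algebra $\g$, and a $G$-manifold $N$. The cotangent bundle $M=T^*N$ has a moment map $\mu:M\to\g^*$, whose set of zeroes $M^0$ carries the symbols of transversally elliptic operators \cite{At}. De Concini, Procesi and Vergne \cite{DPV1} attach to each class in $H^*_{G,c}(M^0)$ an invariant distribution on $\g^*$, its \emph{infinitesimal index}. If the action is free, the reduced space $X:=M^0/G$ is the cotangent bundle of $N/G$. The distribution is then a polynomial, and its coefficients are intersection numbers on $X$.

For a general action, $X$ is a singular symplectic space \cite{SL}. It still retracts on $N/G$, but Poincar\'e duality fails for its cohomology, and intersection numbers have to be taken in the intersection cohomology $\IH^*(X)$. We compute this group for every action. Let $N^r\subset N$ be the open set of points near which the dimension of the orbits is constant. Coefficients are rational.

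\begin{thmA}
For every compact Lie group $G$ and every $G$-manifold $N$, restriction to the part of $X$ lying over $N^r$ gives an isomorphism
$$\IH^*(X)\simeq H^*(N^r/G).$$
\end{thmA}

Thus $\IH^*(X)$ is a ring, the ordinary cohomology of a real orbifold of half the dimension of $X$. When $N=V$ is a real representation, $X$ is the complex variety $V_\C\git G_\C$, and its intersection cohomology is read on the real points.

The reason for Theorem A is microlocal, and it applies to projective quotients as well. We call a representation \emph{orthogonal} if it has an invariant nondegenerate symmetric bilinear form.

\begin{thmB}
Let $X$ be a good quotient of a smooth connected complex variety by a reductive group, and assume that the slice representations at the closed orbits are orthogonal. Then the characteristic cycle of the intersection complex of $X$ is the sum, with multiplicity one, of the conormal varieties of those strata whose stabilizer acts on the slice through a finite group with determinant $1$.
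\end{thmB}

In particular the cycle is irreducible when the stabilizers of the closed orbits are connected. This covers the moduli spaces of semistable vector bundles of any rank and degree on a curve, and the quotients attached to symmetric quivers. Morse theory for the intersection cohomology of these spaces, with holomorphic Morse functions, sees only the open stratum.

\subsection*{Outline of the article}

The first section fixes the notation and states the standard facts that we use.

In the second section we prove the result on which both theorems rest.

\begin{proposition*}
Let a complex reductive group act linearly on $E$, with identity component acting nontrivially. If an invariant polynomial $f$ has an isolated critical point at $0$, then the intersection complex of the quotient has no vanishing cycles for $f$ at the image of $0$.
\end{proposition*}

Here is the idea, for $E=V_\C=T^*V$ and $\re f(v,\phi)=|v|^2-|\phi|^2$. Move the level of the moment map from $0$ to a nonzero coadjoint orbit. On the new level neither $v$ nor $\phi$ can vanish, so $\re f$ increases strictly along the flow $(e^tv,e^{-t}\phi)$ and has no critical point. The decomposition theorem carries this information back to the level zero.

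Theorem A is proved in the third section and Theorem B in the fourth.

The fifth section makes Theorem A explicit. When some point has a finite stabilizer, we reduce the computation to a maximal torus and present $\IH^*(X)$ as a quotient of $H^*_G(N)$. We then show that the infinitesimal index computes the intersection pairing. Finally we treat representations of free groups and of quivers.

\bigskip

We now place these results among earlier ones.

For a torus acting linearly, the cohomology of the set of points with finite stabilizer was computed in \cite{DPV2}. There the infinitesimal index identifies its dual with the Dahmen--Micchelli space of spline theory. In this case $X$ is an affine Lawrence toric variety, and Theorem A can be extracted from \cite{DPV2} and from the work of Hausel and Sturmfels \cite{HS}. A ring structure on the intersection cohomology of the related hypertoric varieties was found by Proudfoot and Webster \cite{PW}.

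The intersection cohomology of algebraic quotients has been computed by Kirwan \cite{Kir} and Kiem \cite{Kie} using partial desingularization. More recently it has been computed through cohomological integrality theorems, by Meinhardt and Reineke \cite{MR} for quivers, and by Hennecart \cite{Hen} and Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP} for general groups. For representations, our presentation \eqref{linear} is equivalent to theirs, and only its proof is new. These works concern algebraic actions. To our knowledge neither the real model of Theorem A, beyond linear actions of tori, nor Theorem B was known. Special cases of Theorem B were known for varieties of matrices of bounded rank \cite{Ra}.

Several ideas are borrowed. Moving the level is the shift desingularization of \cite{MS}. Bounding a characteristic cycle by the critical points on a variety lying above is the principle of \cite{MiS}. The passage to anti-invariants follows Ellingsrud and Str\o mme \cite{ES}, Brion \cite{Br} and Martin \cite{Ma}. The stratification of a torus action by stabilizers is used as in \cite{At,Par}.

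Our results do not cover all symplectic quotients. Remark \ref{needed} shows that orthogonality is essential.

\section{Basic definitions}

\subsection{The reduced cotangent bundle}
The manifold $N$ need not be compact or orientable. The moment map of $M=T^*N$ is
$$\mu(n,\phi)(x)=\Big\langle\phi,\frac{d}{d\epsilon}\Big|_{0}\exp(\epsilon x)n\Big\rangle,\qquad x\in\g .$$
We set $X(N):=\mu^{-1}(0)/G$, or $X_G(N)$ when the group must be specified, and denote by $p:X(N)\to N/G$ the projection. If $U\subset N$ is open and invariant, then $X(U)=p^{-1}(U/G)$.

Take $n\in N$, with stabilizer $K$ and slice representation $V=T_nN/T_n(Gn)$. Write $V=V^K\oplus V_1$ with $V_1$ stable under $K$. The orbit of $n$ has a neighborhood isomorphic to $G\times_KV$, and
\begin{equation}\label{slice}
X_G(G\times_KV)=X_K(V)=T^*V^K\times X_K(V_1),
\end{equation}
compatibly with the projections $p$.

\begin{definition}
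The point $n$ is \emph{regular} if the identity component of $K$ acts trivially on $V$. We denote by $N^r$ the set of regular points, and by $N^f$ the set of points with finite stabilizer.
\end{definition}

This agrees with the definition of $N^r$ in the introduction. If $N/G$ is connected, $N^r$ is the union of the orbits of maximal dimension, so it equals $N^f$ as soon as $N^f\ne\emptyset$. Over $N^r/G$, the map $p$ is locally of the form $T^*V/\Gamma\to V/\Gamma$ with $\Gamma$ finite.

Now let $V$ be any real representation of a compact group $K$. Choose an invariant scalar product, and identify $T^*V$ with $V_\C$ by $(v,\phi)\mapsto v+i\phi$. Then $\mu$ is proportional to the moment map of the unitary representation $V_\C$. By the Kempf--Ness theorem (see \cite{Sch}), the inclusion of $\mu^{-1}(0)$ induces a homeomorphism
\begin{equation}\label{KN}
X_K(V)\simeq V_\C\git K_\C .
\end{equation}
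The scalar product extends to an invariant nondegenerate quadratic form $q$ on $V_\C$, with
\begin{equation}\label{req}
\re q(v+i\phi)=|v|^2-|\phi|^2 .
\end{equation}
By \eqref{slice} and \eqref{KN}, $X(N)$ is locally homeomorphic to normal complex varieties. It is stratified by orbit types, and its dense stratum is symplectic, hence oriented \cite{SL}.

\subsection{Intersection cohomology}
We denote by $\IC_X$ the intersection complex of $X$ for the middle perversity, normalized to be the sheaf $\Q$ in degree $0$ on the dense stratum. For $U$ open in $X$ we set $\IH^*(X,U):=H^*(X,U;\IC_X)$.

We use the following facts from \cite{GM}. The complex $\IC_X$ is local and is invariant under homeomorphisms. It is the constant sheaf on the quotient of a complex manifold by a finite group. If $X$ is oriented of real dimension $2d$, then $\IH^{2d-k}(X)$ is the dual of $\IH^k_c(X)$.

\begin{lemma}\label{collar}
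Assume that $\R_{>0}$ acts on $X$ preserving the strata. Let $\rho:X\to[0,\infty)$ be continuous, with $\rho(tx)=t\rho(x)$. Then the restriction $\IH^*(X)\to\IH^*(\{\rho<\epsilon\})$ is bijective for every $\epsilon>0$.
\end{lemma}
\begin{proof}
The open set $\{\rho>0\}$ is the product $\{\rho=1\}\times\R_{>0}$, and $\IC_X$ is constant along the second factor. So this set has the same intersection cohomology as $\{0<\rho<\epsilon\}$. Apply the Mayer--Vietoris sequence of the covering by $\{\rho>0\}$ and $\{\rho<\epsilon\}$.
\end{proof}

We also need a well known consequence of the decomposition theorem.

\begin{proposition}\label{summand}
If $\pi:Y\to X$ is a proper surjective morphism of irreducible complex varieties, then $\IC_X$ is a direct summand of $R\pi_*\IC_Y$.
\end{proposition}
\begin{proof}
By \cite[6.2.5]{BBD}, $R\pi_*\IC_Y$ is a direct sum of shifted intersection complexes of irreducible local systems on subvarieties of $X$. On a dense open set, $R^0\pi_*\IC_Y$ is a local system containing the constant sheaf. Thus $\IC_X$ is one of the summands.
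\end{proof}

\subsection{Morse groups}\label{morse}
Let $\mathcal F$ be a constructible complex on a complex variety $X$, and let $f$ be a regular function with $f(x)=0$. We set
$$\Phi_f(\mathcal F)_x:=H^*\big(R\Gamma_{\{\re f\ge0\}}\mathcal F\big)_x=\varinjlim_{U\ni x}H^*(U,U\cap\{\re f<0\};\mathcal F).$$
Up to a shift, this is the stalk of the complex of vanishing cycles. By proper base change, if $\pi:Y\to X$ is proper,
\begin{equation}\label{proper}
\Phi_{f\circ\pi}(\mathcal F)_y=0\ \text{ for all }y\in\pi^{-1}(x)\quad\Longrightarrow\quad\Phi_f(R\pi_*\mathcal F)_x=0 .
\end{equation}

Embed $X$ locally in $\C^m$, and assume that $\mathcal F$ is perverse up to a shift. Its \emph{characteristic cycle} is a positive combination of conormal varieties of irreducible subvarieties of $X$. The multiplicities are local in the analytic topology and do not depend on the embedding. The multiplicity of $T^*_x\C^m$ is $\dim\Phi_\ell(\mathcal F)_x$, for $\ell$ a generic affine function vanishing at $x$. We refer to \cite[Ch.~VIII, IX]{KS} and \cite{Gi}.

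\section{A vanishing theorem}

In this section $\G$ is a complex reductive group, with identity component $\G^\circ$, and $E$ is a finite dimensional $\G$-module. We set $X:=E\git\G$ and write $0$ also for the image of the origin in $X$. We assume that \emph{$\G^\circ$ acts nontrivially on $E$}.

\subsection{Shifting the level}
The following construction is the algebraic form of the reduction at a nonzero coadjoint orbit.

\begin{lemma}\label{shift}
There is a flag variety $F$ of $\G^\circ$, with an ample equivariant line bundle $L$, such that:
\begin{enumerate}[(1)]
\item the quotient $Y:=(E\times F)^{ss}\git\G^\circ$ is irreducible, and the natural map $\pi:Y\to X$ is proper and surjective;
\item no point of $\{0\}\times F$ is semistable.
\end{enumerate}
\end{lemma}
\begin{proof}
By our assumption, $\C[E]$ contains a nontrivial irreducible $\G^\circ$-submodule $S$. By the Borel--Weil theorem, there is a flag variety $F$ (a point if $\dim S=1$) and an ample equivariant line bundle $L$ with $H^0(F,L)=S^*$. For $k\ge1$, the module $H^0(F,L^k)$ is irreducible and its highest weight is $k$ times that of $S^*$. So it has no nonzero invariant.

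By definition $Y=\operatorname{Proj}A$, where
$$A=\bigoplus_{k\ge0}A_k,\qquad A_k=\big(\C[E]\otimes H^0(F,L^k)\big)^{\G^\circ}.$$
This algebra is a finitely generated domain, and $A_1\supset(S\otimes S^*)^{\G^\circ}\neq0$. Therefore $Y$ is irreducible, projective and dominant over $\operatorname{Spec}A_0=E\git\G^\circ$. The latter variety maps finitely onto $X$, which gives (1).

For $k\ge1$, an element of $A_k$ restricts on $\{0\}\times F$ to an invariant section of $L^k$, hence to zero. This gives (2).
\end{proof}

\begin{theorem}\label{vanishing}
Let $f\in\C[E]^{\G}$, with $f(0)=0$. Assume that $df$ does not vanish on some punctured neighborhood of $0$ in $E$. Then $\Phi_f(\IC_X)_0=0$.
\end{theorem}
\begin{proof}
Take $\pi:Y\to X$ as in Lemma \ref{shift}. By Proposition \ref{summand} and \eqref{proper}, it is enough to prove that $\Phi_{f\circ\pi}(\IC_Y)_y=0$ for each $y\in\pi^{-1}(0)$.

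Let $w=(z,c)$ be a point of the closed orbit in $(E\times F)^{ss}$ lying over $y$. As $\pi(y)=0$, the closure of $\G^\circ z$ contains $0$. By Lemma \ref{shift}(2), $z\ne0$. So the orbit of $z$ meets every punctured neighborhood of $0$. Since the critical set of $f$ is invariant, we get $df_z\ne0$.

The stabilizer $H$ of $w$ in $\G^\circ$ is reductive. By Luna's slice theorem \cite{Lu}, there is a smooth affine $H$-stable subvariety $S$ through $w$, transverse to the orbit, such that $S\git H\to Y$ is \'etale. Since $df$ vanishes along the orbit, its restriction to $T_wS$ is a nonzero $H$-invariant linear form. Write $T_wS=E'\oplus\C$, where $E'$ is the kernel of this form and $H$ acts trivially on $\C$.

As $H$ is reductive, there is an equivariant morphism $\psi:S\to E'$ with $\psi(w)=0$ whose differential at $w$ is the projection. The map $(\psi,f):S\to E'\oplus\C$ is equivariant and is \'etale at the fixed point $w$. By Luna's fundamental lemma \cite{Lu}, the induced map
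$$S\git H\longrightarrow(E'\git H)\times\C$$
is \'etale at the image of $w$.

Thus, analytically near $y$, the variety $Y$ is a product $Y'\times\C$ and $f\circ\pi$ is the second projection. The complex $\IC_Y$ is the pull back of $\IC_{Y'}$. For $U'$ open in $Y'$, it has the same cohomology on the product of $U'$ by a disc and on the product of $U'$ by an open half disc. Hence $\Phi_{f\circ\pi}(\IC_Y)_y=0$.
\end{proof}

\section{Intersection cohomology of the reduced space}

\subsection{Removing the origin}
We first translate Theorem \ref{vanishing} in terms of the cotangent bundle.

\begin{proposition}\label{origin}
Let $V$ be a real representation of a compact Lie group $K$, on which the identity component of $K$ acts nontrivially. Then
$$\IH^*\big(X(V),X(V\setminus0)\big)=0 .$$
\end{proposition}
\begin{proof}
Consider the open set $X_+\subset X(V\setminus0)$ defined by $|v|>|\phi|$. By \eqref{req}, it is the set $\{\re q>0\}$.

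Apply Lemma \ref{collar} to $X(V)$ and to $X_+$, with the action by homotheties and $\rho=(|v|^2+|\phi|^2)^{1/2}$. The sets $\{\rho<\epsilon\}$ form a basis of neighborhoods of $0$, so
$$\IH^*(X(V),X_+)=\Phi_{-q}(\IC_{X(V)})_0 .$$
Since $q$ is nondegenerate, this group vanishes by \eqref{KN} and Theorem \ref{vanishing}.

Apply now Lemma \ref{collar} to $X(V\setminus0)$, with the action $t(v,\phi)=(v,t\phi)$ and $\rho=|\phi|/|v|$. We get $\IH^*(X(V\setminus0),X_+)=0$. The exact sequence of the triple gives the claim.
\end{proof}

\subsection{The general case}
Let $j:N^r/G\to N/G$ be the inclusion. The following is Theorem A, in a form which is local on $N/G$.

\begin{theorem}\label{main}
Restriction to $X(N^r)$ induces an isomorphism
$$Rp_*\IC_{X(N)}\simeq Rj_*\Q .$$
In particular $\IH^*(X(N))\simeq H^*(X(N^r))=H^*(N^r/G)$.
\end{theorem}
\begin{proof}
Set $\mathcal F:=Rp_*\IC_{X(N)}$. Over $N^r/G$, the map $p$ is locally $T^*V/\Gamma\to V/\Gamma$ with $\Gamma$ finite. So the intersection complex is constant there, and $j^*\mathcal F=\Q$.

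Let $Z$ be the complement of $N^r/G$, and set $\mathcal K:=R\Gamma_Z\mathcal F$. In view of the triangle $\mathcal K\to\mathcal F\to Rj_*j^*\mathcal F$, we have to prove that $\mathcal K=0$.

Assume the contrary. Among the points of $N$ over which $\mathcal K$ has a nonzero stalk, choose $n$ whose stabilizer $K$ has the least dimension, and then the least number of components. The point $n$ is not regular. By \eqref{slice}, we may replace $(G,N)$ by $(K,V)$, with $V=V^K\oplus V_1$. The identity component of $K$ acts nontrivially on $V_1$, and $V^K$ is a closed subset of $Z$.

The points outside $V^K$ have stabilizers strictly contained in $K$. By the choice of $n$, the complex $\mathcal K$ is supported on $V^K$. Hence
$$\mathcal K=R\Gamma_{V^K}\mathcal K=R\Gamma_{V^K}\mathcal F .$$
Let $B\subset V^K$ and $B_1\subset V_1$ be open balls centered at $0$. The cohomology of $\mathcal K$ on $(B\times B_1)/K$ is then
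$$\IH^*\big(T^*B\times X(B_1),\,T^*B\times X(B_1\setminus0)\big)=\IH^*\big(X(B_1),X(B_1\setminus0)\big).$$
There is an equivariant radial diffeomorphism from $B_1$ to $V_1$, so this group is zero by Proposition \ref{origin}. Thus the stalk of $\mathcal K$ over $n$ vanishes, a contradiction.
\end{proof}

\begin{corollary}\label{compact}
Extension by zero is an isomorphism from $H^*_c(X(N^r))$ to $\IH^*_c(X(N))$. If $N/G$ is connected and $N^f\neq\emptyset$, then
$$\IH^*_c(X(N))\simeq H^*_{G,c}\big((T^*N^f)^0\big).$$
\end{corollary}
\begin{proof}
By Poincar\'e duality, the transpose of extension by zero is the restriction map of Theorem \ref{main}. For the second statement, $G$ acts with finite stabilizers on $(T^*N^f)^0$, with quotient $X(N^f)$.
\end{proof}

\begin{example}
\ 

$\bullet$ Let $S^1$ act on $N=\C^2$ by homotheties. Then $X$ is the cone $xy=zw$ in $\C^4$, and $N^r/G$ retracts on $S^2$. The smooth part of $X$ retracts on $S^2\times S^3$, so $X(N^r)$ cannot be replaced by the smooth part in Theorem \ref{main}.

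$\bullet$ Let $U(n)$ act on the complex $n\times k$ matrices, with $n\le k$. Then $X$ is the variety of complex $k\times k$ matrices of rank at most $n$. The regular points are the matrices of rank $n$, so $N^r/G$ retracts on the Grassmannian of $n$-planes in $\C^k$.

$\bullet$ Let $Sp(n)$ act on the quaternionic $n\times k$ matrices, with $n\le k$. Then $X$ is the variety of complex skew $2k\times2k$ matrices of rank at most $2n$. Its intersection cohomology is the cohomology of the Grassmannian of quaternionic $n$-planes in $\mathbb H^k$.
\end{example}

\section{The characteristic cycle}

\subsection{Orthogonal slices}
Let $\G$ be a complex reductive group acting on a smooth connected variety $Z$, with a good quotient $X=Z\git\G$. Take $x\in X$, and a point $z$ of the closed orbit over $x$. Let $H$ be its stabilizer, and write the slice representation as
$$E=T_zZ/T_z(\G z)=E^H\oplus E_1 .$$
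By \cite{Lu}, $X$ is analytically isomorphic near $x$ to
\begin{equation}\label{luna}
E^H\times C,\qquad C:=E_1\git H .
\end{equation}
The \emph{strata} of $X$ are the connected components of the sets on which the conjugacy class of $H$ is constant. In \eqref{luna}, the stratum of $x$ is $E^H\times\{0\}$.

We assume in this section that \emph{all the slice representations $E$ are orthogonal}. A module is orthogonal exactly when it is self-dual and its irreducible summands of symplectic type have even multiplicity. Since $T_z(\G z)$ is always orthogonal, our assumption is equivalent to the orthogonality of the $H$-modules $T_zZ$. It holds if $Z$ is itself an orthogonal module.

\begin{theorem}\label{cc}
The characteristic cycle of $\IC_X[\dim X]$ is the sum of the conormal varieties of the closures of those strata for which the image of $H$ in $GL(E)$ is a finite subgroup of $SL(E)$. Each one has multiplicity $1$.

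In particular, if the stabilizers of the closed orbits are connected, the cycle is the conormal variety of $X$.
\end{theorem}
\begin{proof}
In the model \eqref{luna}, the cycle is the product of the zero section of $T^*E^H$ by the cycle of $\IC_C$. Suppose that the conormal variety of an irreducible subvariety $S$ occurs. Using the model at a general point of $S$, we see that $S$ is there both stable under the translations of $E^H$ and contained in $E^H\times\{0\}$. So $S$ is the closure of a stratum. Its multiplicity $m$ is that of the cotangent space at $0$ in the cycle of $\IC_C$.

If $E_1=0$, the stratum is open and $m=1$. Assume $E_1\ne0$, and embed $C$ in an affine space by homogeneous generators of $\C[E_1]^H$. By Subsection \ref{morse}, we have $m=\dim\Phi_f(\IC_C)_0$, where $f$ is a generic linear combination of these generators.

There is no linear invariant on $E_1$, so the generators of degree $2$ span all the invariant quadratic forms. Since $E_1$ is orthogonal, a generic invariant quadratic form is nondegenerate. Hence $f$ has a nondegenerate critical point at the origin of $E_1$.

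If the identity component of $H$ acts nontrivially, Theorem \ref{vanishing} gives $m=0$.

Otherwise $H$ acts through a finite group $\Gamma$. Then $\IC_C$ is the constant sheaf, and $\Phi_f(\IC_C)_0$ is the space of $\Gamma$-invariants in $\Phi_f(\Q_{E_1})_0$. By Morse theory, this last group is the orientation line of the negative space of the Hessian of $\re f$, taken for a $\Gamma$-invariant Hermitian metric. That negative space is a $\Gamma$-stable real form of $E_1$, so $\Gamma$ acts on its orientation line by the determinant of $E_1$. Thus $m=1$ if this determinant is trivial, and $m=0$ otherwise.

Finally, a connected group acting through a finite group acts trivially, and this happens only on the open stratum.
\end{proof}

\begin{remark}\label{needed}
Let $\C^*$ act on $\C^3$ with weights $1,1,-2$. The stabilizers of the closed orbits are connected, and the quotient is the quadric cone $\C^2/\pm1$. By Theorem \ref{cc} applied to $\{\pm1\}\subset SO(2)$, the cotangent space at the vertex occurs in the characteristic cycle. So the theorem fails without orthogonality.
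\end{remark}

\subsection{Euler obstruction and critical points}
Let $K$ be a maximal compact subgroup of $H$. Since the slice $E$ is orthogonal, we have $E=V_\C$ for a real representation $V$ of $K$. By Lemma \ref{collar} and Theorem \ref{main}, the stalk of the intersection complex is
\begin{equation}\label{stalk}
H^*(\IC_X)_x\simeq H^*(V^r/K).
\end{equation}

\begin{corollary}\label{euler}
Assume that the stabilizers of the closed orbits are connected.
\begin{enumerate}[(1)]
\item The local Euler obstruction of $X$ at $x$ is the Euler characteristic of the stalk of $\IC_X$, that is $\chi(V^r/K)$.
\item Let $f$ be a regular function on $X$ vanishing at $x$, and assume that $x$ is isolated in the image of the critical set of $f$ on $Z$. Embed $X$ near $x$ in $\C^m$, and let $\ell$ be a generic linear form. Then $\dim\Phi_f(\IC_X)_x$ is the number of critical points of $f+\epsilon\ell$ on the open stratum which tend to $x$ as $\epsilon\to0$.
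\end{enumerate}
\end{corollary}
\begin{proof}
By Kashiwara's index theorem (see \cite{Gi}), the constructible function whose characteristic cycle is the conormal variety of $X$ is, up to sign, the Euler obstruction. Both functions in (1) equal $1$ on the open stratum, so (1) follows from Theorem \ref{cc} and \eqref{stalk}.

For (2), extend $f$ to $\C^m$. Suppose that $df_y$ lies in the conormal variety of $X$. By \eqref{luna}, it vanishes on the stratum of $y$. An invariant linear form on the slice $E$ which vanishes on $E^H$ is zero, so the closed orbit over $y$ is critical for $f$. Thus, near $x$, the graph of $df$ meets the conormal variety only over $x$.

The complex $\Phi_f(\IC_X)_x$ is then concentrated in one degree. Its dimension is the local intersection number of the graph of $df$ with the characteristic cycle (\cite{Gi}, \cite[\S9.5]{KS}). A generic small translate of the graph meets the conormal variety transversally and only over the open stratum. The intersection points are the critical points in the statement.
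\end{proof}

\subsection{Vector bundles on a curve}
Let $\Sigma$ be a smooth projective curve of genus $g\ge2$. Let $X$ be the moduli space of semistable vector bundles on $\Sigma$ of given rank and degree, or of given rank and determinant.

\begin{corollary}\label{bundles}
The characteristic cycle of $\IC_X$ is irreducible, and the conclusions of Corollary \ref{euler} hold for $X$.
\end{corollary}
\begin{proof}
The space $X$ is a good quotient of a smooth subvariety of a Quot scheme. A closed orbit corresponds to a bundle $\mathcal E=\bigoplus\mathcal E_i\otimes\C^{m_i}$, where the $\mathcal E_i$ are distinct stable bundles of the same slope and of ranks $r_i$. The stabilizer is the connected group $\prod GL(m_i)$. The slice is
$$\operatorname{Ext}^1(\mathcal E,\mathcal E)=\bigoplus_{i,j}\operatorname{Ext}^1(\mathcal E_i,\mathcal E_j)\otimes\operatorname{Hom}(\C^{m_i},\C^{m_j}),$$
with a trivial summand removed if the determinant is fixed \cite{La}. By Riemann--Roch, $\dim\operatorname{Ext}^1(\mathcal E_i,\mathcal E_j)=\delta_{ij}+(g-1)r_ir_j$. This is symmetric in $i,j$, so the slice is orthogonal.
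\end{proof}

\section{Some consequences}

We now use complex coefficients. Until Subsection \ref{free}, we assume that $G$ and $N$ are connected and that $N^f\neq\emptyset$.

\subsection{Maximal tori}
Let $T$ be a maximal torus of $G$, with Lie algebra $\tg$ and Weyl group $W$. Let $\varpi\in S[\tg^*]$ be the product of the positive roots. We write the superscript ``anti'' for the part of a $W$-module which transforms by the sign character. For every $G$-space $U$, multiplication by $\varpi$ is an isomorphism
\begin{equation}\label{varpi}
H^k_G(U)\simeq H_T^{k+\dim G/T}(U)^{\anti}.
\end{equation}
Denote by $N^f_T\supset N^f$ the set of points whose stabilizer in $T$ is finite.

Let $\mathcal T(\g)=G/N_G(T)$ be the compact manifold of maximal abelian subalgebras of $\g$. It is \emph{acyclic}, meaning that it has the rational cohomology of a point.

\begin{lemma}\label{acyclic}
Let $\kg\neq0$ be the Lie algebra of a closed subgroup of $G$. Then the set
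$$\mathcal Z(\g,\kg):=\{\tg'\in\mathcal T(\g)\mid\tg'\cap\kg\ne0\}$$
is acyclic.
\end{lemma}
\begin{proof}
Assume first that $\kg$ is abelian. For a subspace $\mathfrak b\subset\kg$, the set $\{\tg'\supset\mathfrak b\}$ is the manifold $\mathcal T$ of the centralizer of $\mathfrak b$, so it is acyclic. The spaces $\tg'\cap\kg$ are the infinitesimal stabilizers of a torus acting on a compact manifold, so they are finite in number. Hence $\mathcal Z(\g,\kg)$ is a finite union of sets $\{\tg'\supset\mathfrak b\}$. All the intersections of these sets are again of this form, and we conclude by Mayer--Vietoris.

In general, consider the compact set
$$I:=\{(\tg',\mathfrak s)\in\mathcal T(\g)\times\mathcal T(\kg)\mid\tg'\cap\mathfrak s\neq0\}.$$
It maps onto $\mathcal T(\kg)$ with fibers $\mathcal Z(\g,\mathfrak s)$, and onto $\mathcal Z(\g,\kg)$ with fibers $\mathcal Z(\kg,\tg'\cap\kg)$. These fibers are acyclic by the abelian case. By the Vietoris--Begle theorem, $\mathcal Z(\g,\kg)$ has the cohomology of $\mathcal T(\kg)$.
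\end{proof}

\begin{proposition}\label{antiinv}
The restriction $H^*_T(N^f_T)^{\anti}\to H_T^*(N^f)^{\anti}$ is bijective.
\end{proposition}
\begin{proof}
Let $A=G\times_TN_T^f$ be the set of points of $G/T\times N$ with finite stabilizer in $G$. It contains the open set $A':=G/T\times N^f$. The group $W$ acts freely on both, through the factor $G/T$, and it commutes with $G$. Our map is $H_G^*(A)^{\anti}\to H_G^*(A')^{\anti}$. By the spectral sequence of the Borel construction, it is enough to prove that $H^*(A)^{\anti}\to H^*(A')^{\anti}$ is bijective.

Let $o$ be the pull back of the orientation sheaf of $N$. As $W$ acts on the orientation of $G/T$ by the sign, Poincar\'e duality identifies $H^*(A)^{\anti}$ with the dual of $H_c^*(A/W;o)$, and likewise for $A'$. So we need to prove that $H^*_c((A\setminus A')/W;o)=0$.

The space $(A\setminus A')/W$ maps to $N\setminus N^f$, and $o$ is constant on the fibers. The fiber over a point with infinitesimal stabilizer $\kg\ne0$ is $\mathcal T(\g)\setminus\mathcal Z(\g,\kg)$. By Lemma \ref{acyclic}, its cohomology with compact supports is zero. The Leray spectral sequence with compact supports gives the claim.
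\end{proof}

For an infinitesimal stabilizer $\ag\subset\tg$, the normal bundle of the fixed set $N^\ag$ has an invariant complex structure. So there is a Gysin map $H_T^*(N^\ag)\to H_T^*(N)$. Let $J\subset H^*_T(N)$ be the sum of the images of these maps, for $\ag\neq0$.

\begin{theorem}\label{presentation}
Multiplication by $\varpi$ induces an isomorphism
$$\IH^k(X_G(N))\simeq\IH^{k+\dim G/T}(X_T(N))^{\anti}.$$
Assume moreover that $T$ has finitely many infinitesimal stabilizers in $N$. Then restriction to $N^f$ defines a surjective ring homomorphism
$$\kappa:H^*_G(N)\to\IH^*(X_G(N)),\qquad\ker\kappa=\{\beta\mid\varpi\beta\in J\}.$$
\end{theorem}
\begin{proof}
By Theorem \ref{main}, we have $\IH^*(X_G(N))=H_G^*(N^f)$ and $\IH^*(X_T(N))=H^*_T(N^f_T)$. So the first statement follows from \eqref{varpi} and Proposition \ref{antiinv}. For the same reason, the second one follows if we prove that $H_T^*(N)\to H_T^*(N^f_T)$ is surjective with kernel $J$.

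Let $U_k$ be the open set where the stabilizer in $T$ has dimension at most $k$. The complement of $U_{k-1}$ in $U_k$ is the disjoint union of the closed submanifolds $N^\ag\cap U_k$, with $\dim\ag=k$. On the normal bundle of such a submanifold, $\ag$ has no zero weight. So its Euler class is not a zero divisor \cite[Prop.~13.4]{AB}, and the Gysin sequence breaks into short exact sequences
$$0\to\bigoplus_{\dim\ag=k}H_T^*(N^\ag\cap U_k)\to H^*_T(U_k)\to H_T^*(U_{k-1})\to0 .$$
Hence $H_T^*(N)\to H_T^*(U_k)$ is surjective for all $k$. The same holds with $N^\ag$ in place of $N$.

It is clear that $J$ restricts to zero on $U_0=N_T^f$. Conversely, let $\beta$ vanish on $U_{k-1}$, with $k\ge1$. On $U_k$ it is the image of classes on the sets $N^\ag\cap U_k$, and these classes extend to $N^\ag$. So, modulo $J$, the class $\beta$ vanishes on $U_k$. By induction, a class vanishing on $U_0$ lies in $J$.
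\end{proof}

\begin{example}
\ 

$\bullet$ Let $N=V$ be a real representation, and let $\Lambda$ be the list of its nonzero weights, one from each pair $\pm a$. Then $J$ is the ideal $I_\Lambda\subset S[\tg^*]$ of \cite{DPV2}. It is generated by the products $\prod_{a\in\Lambda\setminus h}a$, where $h$ runs over the hyperplanes of $\tg^*$ spanned by elements of $\Lambda$. Thus
\begin{equation}\label{linear}
\IH^*(V_\C\git G_\C)=S[\g^*]^G/\mathcal I_V,\qquad\mathcal I_V:=\{P\mid\varpi\,P|_\tg\in I_\Lambda\}.
\end{equation}

$\bullet$ Let $N$ be the space of configurations of $n\ge3$ distinct points of $\R^3$ with center of mass at $0$, and let $G=SO(3)$. Then $X$ is the reduced phase space of the $n$-body problem at angular momentum zero. The Poincar\'e series of $H_G^*(N)$ is $(1-t^4)^{-1}\prod_{k=1}^{n-1}(1+kt^2)$. The set $N^T$ has $n!$ contractible components, of codimension $2n-2$, which $W$ permutes freely. We obtain
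$$\sum_k\dim\IH^k(X)\,t^k=\frac{\prod_{k=2}^{n-1}(1+kt^2)-\frac{n!}{2}\,t^{2n-4}}{1-t^2}.$$
\end{example}

\subsection{The infinitesimal index}
By Corollary \ref{compact}, a class $\alpha\in\IH_c^*(X)$ is represented by a compactly supported equivariant class on $(T^*N^f)^0$. Extending it by zero, we get a class in $H^*_{G,c}(M^0)$, and so a distribution $\infdex(\alpha)$ on $\g^*$.

The infinitesimal index is local, and it is computed in \cite{DPV1} for free actions. The result is the polynomial density
\begin{equation}\label{density}
\infdex(\alpha)(\xi)=i^{\dim G}\int_{X(N^f)}\alpha\int_Ge^{i\langle R,g\xi\rangle}dg,
\end{equation}
where $R$ is the curvature of a connection. The proof there puts the action form in a normal form by means of a connection and then integrates over $\g^*$. It therefore applies whenever the stabilizers are finite, the integral being taken over the orbifold $X(N^f)$.

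\begin{corollary}
\begin{enumerate}[(1)]
\item For $\alpha\in\IH^*_c(X)$ and $\beta\in H^*_G(N)$, the distribution $\infdex(\alpha\beta)$ is a polynomial density. Up to a nonzero constant independent of $\alpha$ and $\beta$, its value at $0$ is the intersection pairing of $\alpha$ with the class of $\beta$ in $\IH^*(X)$.
\item If $N=V$ is a representation, $\infdex$ is an isomorphism from the space $\IH_c^*(V_\C\git G_\C)$ onto the space of invariant polynomials on $\g^*$ annihilated by the differential operators in $\mathcal I_V$.
\end{enumerate}
\end{corollary}
\begin{proof}
Under the isomorphisms of Theorem \ref{main} and Corollary \ref{compact}, the intersection pairing is integration over $X(N^f)$. So (1) is Formula \eqref{density} at $\xi=0$.

The pairing $(P,Q)\mapsto(P(-i\partial)Q)(0)$ between $S[\g^*]^G$ and the invariant polynomials on $\g^*$ is perfect in each degree. By \eqref{density}, $\infdex(\alpha)$ corresponds, up to a constant, to the linear form $P\mapsto\int\alpha\,\kappa(P)$. By Poincar\'e duality and \eqref{linear}, each linear form vanishing on $\mathcal I_V$ is obtained from exactly one $\alpha$. Since $\mathcal I_V$ is an ideal, the form attached to $Q$ vanishes on $\mathcal I_V$ if and only if $\mathcal I_V$ annihilates $Q$.
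\end{proof}

For a torus, the space in (2) is the Dahmen--Micchelli space, and we recover the isomorphism of \cite{DPV2}.

\subsection{Free groups}\label{free}
Let $G$ be connected, and let $F_m$ be the free group on $m\ge2$ generators. Call a homomorphism $F_m\to G$ \emph{irreducible} if its centralizer is finite modulo the center of $G$. Florentino and Lawton \cite{FL} proved that the character variety of $F_m$ in $G_\C$ retracts on the one in $G$. The analogue for intersection cohomology is the following.

\begin{corollary}
We have
$$\IH^*\big(\operatorname{Hom}(F_m,G_\C)\git G_\C\big)\simeq H^*\big(\operatorname{Hom}^{\rm irr}(F_m,G)/G\big).$$
\end{corollary}
\begin{proof}
Identify $T^*G$ with $G_\C$ by $(g,y)\mapsto ge^{iy}$. The function $|y|^2$ is a strictly plurisubharmonic exhaustion, invariant under $G\times G$, and its $d^c$ is proportional to the canonical action form \cite{Ha}. Take $N=G^m$, with the action by conjugation. Then $M^0$ is the Kempf--Ness set of the function $\sum|y_j|^2$ on $G_\C^m$. By the Kempf--Ness theorem for Stein manifolds \cite{Hei,HL}, $M^0/G$ is homeomorphic to $G_\C^m\git G_\C$. Since $G$ is topologically generated by two elements, $N^r$ is the set of irreducible homomorphisms. Apply Theorem \ref{main}.
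\end{proof}

\subsection{Symmetric quivers}
Let $Q$ be a quiver with as many arrows from $i$ to $j$ as from $j$ to $i$. Let $d$ be a dimension vector for which simple representations exist, and set $X_d:=\operatorname{Rep}(Q,d)\git\prod GL(d_i)$. By \cite{MR}, the refined Donaldson--Thomas invariant $DT_d$ is, up to normalization, the Poincar\'e polynomial of $\IH^*(X_d)$.

Choose an involution $a\mapsto a^*$ of the set of arrows, which reverses them and fixes the loops. A \emph{$*$-representation} is a representation on the Hermitian spaces $\C^{d_i}$ in which $a^*$ acts by the adjoint of $a$. Let $\mathcal S_d$ be the set of unitary equivalence classes of simple $*$-representations.

\begin{corollary}
The space $\mathcal S_d$ is a manifold without odd rational cohomology, and its Poincar\'e polynomial is the normalized invariant $DT_d$. Its Euler characteristic is the local Euler obstruction of $X_d$ at the origin.
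\end{corollary}
\begin{proof}
The $*$-representations form a real form $V$ of $\operatorname{Rep}(Q,d)$, stable under $G=\prod U(d_i)/U(1)$. They are semisimple, and the simple ones are those with trivial stabilizer. Simple ones exist, because $V$ is Zariski dense in $\operatorname{Rep}(Q,d)$. So $V^r/G=\mathcal S_d$ is a manifold. The first assertion now follows from Theorem \ref{main} and \eqref{linear}. The stabilizers in $\prod GL(d_i)$ are unit groups of algebras, hence connected, so Corollary \ref{euler} gives the second.
\end{proof}

For the quiver with $m\ge2$ loops, $\mathcal S_d$ is the space of $m$-tuples of Hermitian $d\times d$ matrices without a common proper nonzero invariant subspace, up to unitary conjugation. By Reineke's formula \cite{Re}, its Euler characteristic is
$$\frac1{d^2}\sum_{e\mid d}\text{\rm M\"ob}(d/e)\,(-1)^{(m-1)(d-e)}\binom{me-1}{e-1},$$
where $\text{\rm M\"ob}$ is the M\"obius function. This number is therefore the Euler obstruction of the variety of invariants of $m$ matrices at the origin. For $m=g$, it is also the Euler obstruction, at the trivial bundle, of the moduli space of bundles of rank $d$ and degree $0$ on a curve of genus $g$.

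Finally, let $f$ be the trace of a potential on $Q$ whose critical points in $X_d$ are isolated. The groups $\Phi_f(\IC_{X_d})_x$ are the stalks of the BPS sheaf of Davison and Meinhardt \cite{DM}. By Corollary \ref{euler}(2), their dimensions are actual counts: they are the numbers of simple representations which are critical for a generic small invariant perturbation of $f$ and lie near $x$.

\end{document}
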